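\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\HH}{\mathbb H^3}
\newcommand{\CC}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\begin{document}

\begin{center}
{\Large The second largest volume of representations\\ of hyperbolic $3$-manifold groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be a hyperbolic $3$-manifold of finite volume with systole $s$. Up to conjugation, the holonomy is the only representation of $\pi_1(M)$ into ${\rm PSL}(2,\CC)$ of maximal volume.

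We determine the representations that come next, among those that are unipotent on the cusps. We do this when $s$ is below a universal constant, and when $M$ is closed and $s$ is above a universal constant. Each of these representations is obtained by branching the holonomy along one closed geodesic.

It follows that the second largest volume is $\vol(M)-\frac{3\pi}{2}s$, up to an error $o(s)$ in the first case and $O(se^{-s/2})$ in the second. The estimates do not depend on the volume or on the topology of $M$.
\end{abstract}

\section{Introduction}

Let $M=\HH/\Gamma$ be a complete, oriented hyperbolic $3$-manifold of finite volume, closed or cusped. A representation $\rho:\Gamma\to{\rm PSL}(2,\CC)$ has a volume, which is the integral over $M$ of the Jacobian of a suitable equivariant map. Francaviglia~\cite{F}, extending work of Dunfield~\cite{D}, proved that this number depends only on $\rho$, that the {\em deficit}
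$$\df(\rho)=\vol(M)-|\vol(\rho)|$$
is non-negative, and that the deficit vanishes only if $\rho$ is conjugate to the holonomy of $M$. Here conjugation is taken in the full group ${\rm Isom}(\HH)$.

This rigidity theorem was extended to other dimensions and target groups in \cite{FK}, \cite{BBI1} and \cite{BBI2}. Francaviglia and Savini~\cite{FS} showed that it is stable: on a fixed $M$, representations whose deficit tends to zero converge to the holonomy up to conjugation. Soma~\cite{So} obtained a related result for degree-one maps between closed manifolds of bounded volume. These theorems do not say how large the deficit of another representation must be, or which representation has the least deficit.

We answer both questions at the two ends of the range of the systole $s$, the length of a shortest closed geodesic. A representation is {\em boundary-unipotent} if it sends every parabolic element to a parabolic element or to the identity. This is no condition if $M$ is closed. If $M$ has cusps, it excludes the continuous Dehn surgery deformations of the holonomy.

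Sections~\ref{s def} and~\ref{s smooth} express the deficit as the integral of a density attached to the boundary map of $\rho$, and study the regions where this density is small. In Section~\ref{s rat} we prove that boundary maps whose deficit in balls grows linearly converge to rational maps, and that a critical point of local degree $k$ costs $\frac\pi2(k^2-1)$ per unit length. In Section~\ref{s br} we construct representations branched along a geodesic and prove their uniqueness. Section~\ref{s rig} contains the main result.

\medskip\noindent
{\bf Theorem \ref{t main}} {\em Let $1<\lambda<\lambda'<2$. There is $s_0$, depending only on $\lambda$ and $\lambda'$, such that the following holds if $s<1/s_0$, or if $M$ is closed and $s>s_0$.
\begin{enumerate}
\item To each closed geodesic $\gamma$ of length $\ell\le\lambda's$ there corresponds a boundary-unipotent representation $\rho_\gamma$ with
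$$\vol(\rho_\gamma)=\vol(M)-\frac{3\pi}2\,\ell+E.$$
Uniformly in $M$ and $\gamma$, we have $E=o(s)$ as $s\to0$ and $E=O(\ell e^{\ell/2-s})$ as $s\to\infty$.
\item Every boundary-unipotent $\rho$ with $\df(\rho)\le\frac{3\pi}2\lambda s$ is conjugate to the holonomy or to one of the $\rho_\gamma$.
\end{enumerate}}

In the same section we prove a statement for all manifolds and all representations. Let $M_0$ be $M$ minus the cusps of its thin part, for a fixed Margulis constant.

\medskip\noindent
{\bf Theorem \ref{t all}} {\em For each $\eta>0$ there is $\e>0$, independent of $M$, with the following property. If $\df(\rho)\le\min\{\e,(\frac{3\pi}2-\eta)s\}$, then $\rho$ is the holonomy of a hyperbolic metric on $M_0$ that is $(1+\eta)$-bi-Lipschitz to the given one. If moreover $\rho$ is boundary-unipotent, then it is conjugate to the holonomy of $M$.}

\medskip
Let $\gap(M)$ be the infimum of the deficits of the boundary-unipotent representations that are not conjugate to the holonomy. The first of the consequences collected in Section~\ref{s cor} is the following.

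\medskip\noindent
{\bf Corollary \ref{c gap}} {\em As $s\to0$ we have $\gap(M)=(\frac{3\pi}2+o(1))s$. For closed $M$ we have $\gap(M)=\frac{3\pi}2s+O(se^{-s/2})$ as $s\to\infty$, and $\gap(M)\ge cs$ for all $s$, with a universal $c>0$.}

\medskip
For small $s$, part (1) of Theorem~\ref{t main} is not new. One can take the holonomy of the cone structure of angle $4\pi$ along $\gamma$, whose volume is given by the asymptotics of Neumann and Zagier~\cite{NZ}, made uniform by Hodgson and Kerckhoff~\cite{HK}. The new statements are part (2) at both ends and part (1) for large $s$. We do not treat cusped manifolds of large systole, and our constants are not effective.

\section{General definitions}\label{s def}

We write $G={\rm PSL}(2,\CC)$ and $S=\partial\HH$, and we let $o=(0,1)$ in the model $\CC\times\mathbb R^+$. For $x\in\HH$ we identify $S$ with the unit sphere of $T_x\HH$. This gives a chordal distance $d_x$ and a probability measure $\mu_x$ on $S$. The geodesic from $0$ to $\infty$ is called {\em the axis}. In cylindrical coordinates around it the metric is $dr^2+\sinh^2r\,d\vartheta^2+\cosh^2r\,dt^2$. The letters $C$ and $c$ denote positive universal constants, which may change from line to line. For standard facts on quasiconformal maps and on the Schwarzian derivative $\mathcal Sf$ we refer to \cite{Le}.

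The volume of $\rho$ is computed with a {\em pseudo-developing map}. This is a piecewise smooth equivariant map which, far out in each cusp, is a geodesic cone to a fixed point of the image of the cusp group. We use three facts from \cite{F}: the result is independent of all choices, the volume of such a cone is at most the area of its base, and elementary representations have volume zero. Conjugation by a reflection changes the sign of the volume, so we always assume $\vol(\rho)\ge0$.

\begin{defi}[Natural map \cite{DE}, \cite{BCG}]
A measurable map $\xi:S\to S$ is {\em admissible} if the preimage of each point is a null set. Its {\em natural map} $F=F_\xi$ sends $x\in\HH$ to the unique $y\in\HH$ such that $\int\xi(\theta)\,d\mu_x(\theta)=0$ in $T_y\HH$. Its {\em density} is $\delta=\delta_\xi=1-\det dF$.
\end{defi}

The map $F$ is smooth, and $F_{g\xi h}=gF_\xi h$ for isometries $g,h$. If $F(x)=x$, differentiating the defining equation gives
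\begin{equation}\label{e dF}
dF_x=2(I-H)^{-1}L,\qquad H=\int\xi\otimes\xi\,d\mu_x,\quad L=\int\xi\otimes\theta\,d\mu_x.
\end{equation}
Let $\|\xi-\xi'\|_x$ be the $L^2(\mu_x)$-norm of $d_x(\xi,\xi')$. On compact sets, the defining equation and its derivatives in $(x,y)$ are Lipschitz functions of $\xi\in L^2$. The implicit function theorem then gives two properties.
\begin{itemize}
\item If $\xi_j\to\xi$ in measure and all maps are admissible, then $F_{\xi_j}\to F_\xi$ smoothly on compact sets.
\item If $\|\xi-\id\|_x\le c$, then $F$ is $C\|\xi-\id\|_x$-close to the identity in $C^2(B(x,1))$.
\end{itemize}

\begin{defi}[Normalized limit]
We say that $\xi_j$ {\em converges to $f$ after normalization} if $g_j\xi_j\to f$ in measure for some $g_j\in G$. The limit {\em seen from $x_j$} is such a limit, taken in coordinates in which $x_j=o$.
\end{defi}

\begin{rem}\label{r norm}
Suppose that $g_j\xi_j$ and $g_j'\xi_j$ converge in measure on a disc to non-constant holomorphic maps $f$ and $f'$. Then $g_j'g_j^{-1}$ converges to some $g\in G$, and $f'=gf$. Indeed, a divergent sequence in $G$ has a subsequence that converges to a constant away from one point.
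\end{rem}

The next lemma is the Jacobian estimate of \cite{BCG} with its remainder.

\begin{lemma}\label{l bcg}
We have $|\det dF|\le1$. If $\beta(x)=\inf_{g\in G}\|g\xi-\id\|_x$, then $c\beta^2\le\delta\le C\beta^2$.
\end{lemma}

\begin{proof}
Assume $F(x)=x$. Put $\xi'=\xi-3L\theta$ and $H'=\int\xi'\otimes\xi'\,d\mu_x$, so that $H=3LL^T+H'$. Since $H\le I$, we get $27(\det L)^2\le(1-\|H'\|)\det H$. Let $e_2,e_3$ be the elementary symmetric functions of the eigenvalues of $H$. As $\tr H=1$, we have $3e_3\le e_2^2$ and $e_2=\frac13-\frac12|H-I/3|^2$. Hence
$$\det(I-H)=e_2-e_3\ge\sqrt{3e_3}\,(1-e_2/3),$$
and (\ref{e dF}) gives
$$|\det dF|\le\frac{\sqrt{1-\|H'\|}}{1+\frac3{16}|H-I/3|^2}.$$
If $\delta$ is small, then $\det L>0$, and both $\int|\xi'|^2d\mu_x=\tr H'$ and $|H-I/3|^2$ are at most $C\delta$. So $3L$ is $C\sqrt\delta$-close to a rotation, and $\beta^2\le C\delta$.

If $\beta$ is small, we can arrange $F(x)=x$ and $\|\xi-\id\|_x\le C\beta$. Then $L$ and $H$ equal $I/3+O(\beta)$, with $\tr H=1$ and $\tr L=1-\frac12\|\xi-\id\|_x^2$. By (\ref{e dF}), $\delta\le C\beta^2$. The remaining cases are trivial, because $\delta$ and $\beta$ are at most $2$.
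\end{proof}

The metrics $d_x,d_{x'}$ and the measures $\mu_x,\mu_{x'}$ are comparable for nearby points. Thus we have a Harnack inequality
\begin{equation}\label{e har}
\delta(x')\le C\delta(x)\qquad\text{if }d(x,x')\le1.
\end{equation}
We fix a sufficiently small universal $\e_0>0$. If $\delta(x)\le\e_0$, there is $g\in G$ with
\begin{equation}\label{e close}
\|g\xi-\id\|_x+\|gF-\id\|_{C^2(B(x,1))}\le C\sqrt{\delta(x)}.
\end{equation}

A non-elementary $\rho$ has an admissible equivariant map $\xi$, its {\em boundary map} (see \cite[Section 2]{FS}). Its density descends to $M$. We need a signed form of an inequality from \cite{FK} and \cite{FS}.

\begin{prop}\label{p int}
If $\vol(\rho)>0$, then $\df(\rho)=\int_M\delta$.
\end{prop}

\begin{proof}
Only the cusps need an argument. Put a cusp at $\infty$, with lattice $\Lambda$ and fundamental parallelogram $Q$, and let $T_h$ be its torus at height $h$. Coning $F$ beyond these tori gives a pseudo-developing map. So it suffices to show that the area of $F|_{T_h}$ tends to zero.

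Let $x=(z,h)$ with $z\in Q$, and put $y=F(x)$ and $\nu=\xi_*\mu_x$. The least eigenvalue of $I-H$ is
$$\kappa=\min_{v\in T_y\HH,\ |v|=1}\int(1-\langle v,\zeta\rangle^2)\,d\nu(\zeta),$$
and the other two are at least $1/2$. Hence $F$ multiplies areas by at most $C/\kappa$. The area of $T_h$ is $O(h^{-2})$, so it is enough to prove $\kappa\ge c/h$ for large $h$. In this proof the constants may depend on $\rho$.

Let $\nu_Q$ be the image under $\xi$ of the normalized Lebesgue measure of $Q$. It has no atoms, and $\nu$ is comparable to $\sum_{w\in\Lambda}\mu_x(Q+w)\,\rho(w)_*\nu_Q$. There are three cases.

If $\rho(\Lambda)$ is relatively compact, then no weak limit of the measures $\nu$ has atoms. So $\kappa$ is bounded below.

If $\rho(\Lambda)$ is unipotent and non-trivial, we may assume $\xi(z+w)=\xi(z)+u(w)$ with $u\ne0$ real-linear. Then $h^{-1}\xi(hz)$ converges in measure to the admissible map $u$. Again $\kappa$ is bounded below.

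Otherwise we may assume $\log|\xi(z+w)|=\log|\xi(z)|+u(w)$ with $u:\CC\to\mathbb R$ linear and non-zero. Then $h^{-1}\log|\xi(hz)|\to u(z)$ in measure. Let $(0,e^t)$ be the projection of $y$ to the axis. The $\nu$-measure of $\{|\log|\zeta|-t|\le\sqrt h\}$ tends to zero. On the other hand, a disc of angular radius $\pi/3$ seen from $y$ has $\nu$-measure at most $3/4$, by the definition of $y$. It follows that $y$ stays at bounded distance from the axis. It also follows that each of the two complementary discs of the above annulus has measure at most $3/4$, whence $|t|\le Ch$. There are thus at least $ch$ elements $w\in\Lambda$ with $|w|\le Ch$ and $|u(w)-t|\le C$. For each of them $\rho(w)^{-1}y$ lies in a fixed compact set, so the cell $Q+w$ contributes at least $ch^{-2}$ to $\kappa$. This gives $\kappa\ge c/h$.
\end{proof}

\section{The smoothing}\label{s smooth}

Where $\delta$ is small along the boundary of a convex set, $\xi$ can be replaced by a locally quasiconformal map. The construction is a variant of the hyperbolic Gauss map of Epstein~\cite{Ep}.

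\begin{defi}[Smoothing]
Let $Y\subset\HH$ be a compact convex set or a closed horoball. Let $p$ be the nearest-point retraction from $S$ (minus the centre of the horoball) to $\partial Y$. We define $\xi^Y(\theta)$ as the endpoint of the ray that starts at $F(p(\theta))$ with direction $dF_{p(\theta)}(\theta)$, whenever this vector is non-zero.
\end{defi}

\begin{lemma}\label{l loc}
Suppose that $x=p(\theta_0)$ satisfies $\delta(x)\le\e_0$, and let $g$ be as in {\rm(\ref{e close})}. On the disc $U(\theta_0)=\{d_x(\cdot,\theta_0)<1/2\}$, the map $g\xi^Y$ is $C\sqrt{\delta(x)}$-close to the identity in the Lipschitz norm. In particular $\xi^Y$ is a $(1+C\sqrt{\delta(x)})$-quasiconformal embedding of this disc.
\end{lemma}

\begin{proof}
By convexity, $\theta$ and $\theta'$ are separated by the two planes orthogonal to $[p(\theta),p(\theta')]$ at its ends. Hence $\tanh d(p(\theta),p(\theta'))\le d_{p(\theta)}(\theta,\theta')$. So $p$ maps $U(\theta_0)$ into $B(x,1)$ with a universal Lipschitz constant. Now apply (\ref{e close}).
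\end{proof}

\begin{lemma}\label{l app}
Let $\xi_j$ be admissible, let $o\in Y_j$ with $d(o,\partial Y_j)\to\infty$, and let $\Omega\subset S$ be open. Suppose that, on each compact subset of $\Omega$, the function $\delta_j\circ p_j$ is eventually at most $\e_0$ and tends to zero in measure. If $\xi_j^{Y_j}\to f$ locally uniformly on $\Omega$, then $\xi_j\to f$ in measure on $\Omega$.
\end{lemma}

\begin{proof}
Let $\theta_0$ range over a compact subset of $\Omega$, and put $x=p_j(\theta_0)$. The directions from $x$ to $o$ and to $\theta_0$ form an angle of at least $\pi/2$. So on $U=U(\theta_0)$ the distance $d_o$ is comparable to $e^{-d(o,x)}d_x$. In particular the $d_o$-diameter of $U$ tends to zero.

Let $U'$ be the concentric disc of half the radius. By (\ref{e close}), Lemma~\ref{l loc} and Chebyshev's inequality, $\xi_j(\theta)\in\xi_j^{Y_j}(U)$ for all $\theta\in U'$ outside a subset of proportion $C\delta_j(x)$. Cover the compact set by discs $U'$ chosen by Vitali's lemma. By (\ref{e har}), the exceptional subsets have total measure at most $C\int\delta_j\circ p_j\,d\mu_o$, where the integral is over a slightly larger compact set. This tends to zero.
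\end{proof}

\begin{prop}\label{p cusp}
For each $\e>0$ there is $\e'>0$ such that the following holds for all $M$ and all non-elementary boundary-unipotent $\rho$. If $\delta\le\e'$ on $\partial M_0$, then $\delta\le\e$ on the cusps. If $\delta\le\e'$ on $M_0$, then $\rho$ is conjugate to the holonomy.
\end{prop}

\begin{proof}
Let $Y$ be a horoball centred at $\infty$ that covers a cusp. The map $\xi^Y:\CC\to S$ is equivariant, locally injective and quasiregular. Write $\xi^Y=f\circ\varphi$, where $f$ is meromorphic and $\varphi$ is a quasiconformal homeomorphism that conjugates the cusp lattice to a lattice. Then $\mathcal Sf$ is entire and doubly periodic, hence constant. So, up to $G$, either $f=z$ or $f=e^{az}$ with $a\neq0$. In the second case $\rho$ is not unipotent on the cusp. Thus $\xi^Y$ extends to a $(1+C\sqrt{\e'})$-quasiconformal homeomorphism of $S$.

Consider now a sequence with $\e_j'\to0$ and points $x_j\in Y_j$. If $d(x_j,\partial Y_j)$ is bounded, then $\delta_j(x_j)\to0$ by (\ref{e har}). If it tends to infinity, then the smoothings, seen from $x_j$, converge uniformly to the identity. So $\delta_j(x_j)\to0$ by Lemma~\ref{l app}. This proves the first claim.

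For the second claim we may assume that $\delta\le\e_0$ on all of $M$. Then $F$ is locally $2$-bi-Lipschitz, hence a covering, hence a bi-Lipschitz diffeomorphism of $\HH$. So $\rho$ is an isomorphism onto a lattice, and Mostow--Prasad rigidity applies.
\end{proof}

\section{Comparison with rational maps}\label{s rat}

No group acts in this section.

\begin{teo}\label{t rat}
Let $\xi_j$ be admissible maps. Suppose that, for some $K$, we have $\limsup_j\int_{B(o,T)}\delta_j\le KT$ for all $T\ge1$. Then a subsequence converges after normalization to a non-constant rational map.
\end{teo}

\begin{proof}
{\em Step 1: good radii.} We may assume that the measures $\delta_j\,d\vol$ converge weakly to a measure $m$ with $m(B(o,T))\le KT$. Apply the Hardy--Littlewood maximal inequality to the radial distribution of $m$. We get $K'$ and $T_n\to\infty$ such that the shell $\Sigma_n(u)=\{|d(o,\cdot)-T_n|\le u\}$ has mass at most $K'u$ for all $u\ge1$.

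By (\ref{e har}) there is $c_0$ such that $\int_{B(x,1)}\delta<c_0$ implies $\delta(x)\le\e_0$. Put $Z=\{x:m(\overline B(x,2))\ge c_0\}$. Then $Z\cap\Sigma_n(u)$ is covered by $CK'u$ unit balls. Let $B_j=\overline B(o,T_j)$. Passing to a subsequence of the $\xi_j$, we may assume
\begin{equation}\label{e diag}
\delta_j\le\e_0\ \text{ on }B_j\setminus Z,\qquad\int_{\Sigma_j(1)}\delta_j\le2K'.
\end{equation}
Fix $u_0$, large in terms of $K'$. Let $E_n\subset S$ consist of the radial projections of the centres of the unit balls that cover $Z\cap\Sigma_n(u_0)$. The cardinality of $E_n$ is bounded, so we may assume that $E_n$ converges to a finite set $E$. Put $r_n=e^{-T_n}$. Call $\theta\in S$ {\em $n$-free} if $d_o(\theta,E_n\cup E)\ge C_1r_n$, where $C_1$ is a large universal constant.

{\em Step 2: convergence near a free point.} Let $\theta$ be $n$-free. For $r\in[r_n,2r_n]$, let $P_r$ be the plane bounded by the circle of centre $\theta$ and $d_o$-radius $r$. Its distance from $o$ is $T_n+O(1)$, and it misses $Z\cap\Sigma_n(u_0)$. A unit ball at distance $T_n+u$ from $o$ meets $P_r$ only for $r$ in an interval of length $Ce^{-u}r_n$. We chose $u_0$ so large that $\sum_{u\ge u_0}CK'ue^{-u}<1$. Therefore some $P_r$ misses $Z$.

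Let $Y_j$ be the intersection of $B_j$ with the half-space bounded by $P_r$ on the side of $\theta$. Since $E_j\to E$, the boundary of $Y_j$ misses $Z$ for large $j$. By Lemma~\ref{l loc}, $\xi_j^{Y_j}$ is a local homeomorphism of the sphere. Hence it is a homeomorphism, with uniformly bounded dilatation. After normalization, a subsequence converges uniformly to a homeomorphism $f$.

Let $\Omega$ be the open disc of centre $\theta$ and radius $r_n$. On its compact subsets $\xi_j^{Y_j}=\xi_j^{B_j}$ for large $j$. By (\ref{e har}) and (\ref{e diag}), the average of $\delta_j$ over $\partial B_j$ tends to zero. So the complex dilatations tend to zero in measure on $\Omega$, and $f$ is conformal there. By Lemma~\ref{l app}, the normalized $\xi_j$ converge in measure on $\Omega$ to the univalent map $f$. This argument applies to any subsequence.

{\em Step 3: the limit is rational.} The discs of Step 2 cover the connected set $S\setminus E$. By Remark~\ref{r norm} and a diagonal argument, one normalization gives a limit $f$ on all of $S\setminus E$. It is holomorphic, and univalent on each of these discs. The Kraus--Nehari bound gives $|\mathcal Sf|\le Cr_n^{-2}$ at all $n$-free points.

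Let $z$ be a coordinate centred at a point of $E$. Since $E_n$ has bounded cardinality, there are circles $|z|=O(r_n)$ that consist of $n$-free points. Thus $z^2\mathcal Sf$ is bounded on a sequence of circles shrinking to $0$. By the maximum principle it is bounded near $0$. So $f$ is a ratio of solutions of $v''+\frac12(\mathcal Sf)v=0$, an equation with at worst a regular singular point at $0$. Being single-valued, $f$ is meromorphic at $0$.
\end{proof}

We now compute the cost of a critical point. Put $\tau(k)=\frac\pi2(k^2-1)$. The natural map of $z^2$ has been studied by Luo~\cite[Appendix A]{Lu}.

\begin{lemma}\label{l tau}
The density of $z^k$ depends only on the distance $r$ from the axis, and it tends to zero as $r\to\infty$. Its integral over $\{0\le t\le1\}$ is $\tau(k)$.
\end{lemma}

\begin{proof}
By symmetry, the natural map has the form $(r,\vartheta,t)\mapsto(\varrho(r),k\vartheta,kt)$ with $\varrho(0)=0$. So the integral of $\delta$ over the part of $\{0\le t\le1\}$ within distance $r$ of the axis is
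\begin{equation}\label{e tau}
\pi\big(\sinh^2r-k^2\sinh^2\varrho(r)\big).
\end{equation}
In the coordinate $\zeta=(z-1)/(z+1)$, the map $z^k$ becomes
\begin{equation}\label{e osc}
kq(\zeta),\qquad q(\zeta)=\zeta+a\zeta^3+O(\zeta^5).
\end{equation}
The point $x=(0,h)$, with $h=e^{-r}$, is at distance $r$ from the old axis. Seen from $x$, the map $q$ converges to the identity as $h\to0$. So $\delta(x)\to0$, and $F_q(x)=(0,h')$ with $h'/h\to1$. We have $e^{-\varrho}=kh'$, and $h'$ is determined by
$$\int\frac{h'^2}{h'^2+|q|^2}\,d\mu_x=\frac12=\int\frac{h^2}{h^2+|\zeta|^2}\,d\mu_x.$$
Replace $h'$ by $h$. On a small fixed disc about $0$, the integrands then differ by
$$-\frac{2h^2|\zeta|^2\,{\rm Re}(a\zeta^2)}{(h^2+|\zeta|^2)^2}+O(h^2|\zeta|^2).$$
The first term has integral zero, and the second has integral $O(h^4\log(1/h))$. Outside the disc, $\mu_x$ is $O(h^2)$ times a fixed measure and both integrands tend boundedly to zero. So the two integrals differ by $o(h^2)$. The derivative of the left side in $\log h'$ is bounded below near $h'=h$. Hence $\varrho=r-\log k+o(e^{-2r})$, and (\ref{e tau}) tends to $\tau(k)$.
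\end{proof}

\begin{cor}\label{c tau}
Let $f$ be a non-constant rational map, and let $k_1,\dots,k_n$ be the local degrees of its critical points in $\CC$. Let $\mathcal O$ be the horoball of points of height at least $1$. Then
$$\liminf_{T\to\infty}\frac1T\int_{B(o,T)\setminus\mathcal O}\delta_f\ \ge\ \sum_i\tau(k_i)\ \ge\ \frac{3\pi}2\sum_i(k_i-1).$$
\end{cor}

\begin{proof}
Seen from points going out along the ray from $o$ to the $i$-th critical point, $f$ converges to $z^{k_i}$. These rays diverge from each other and from $\mathcal O$. Integrate over tubes of fixed radius around them, and then let the radius grow.
\end{proof}

\section{Branched representations}\label{s br}

Fix $\lambda'<2$. In this section $s$ is sufficiently small, or $M$ is closed and $s$ is sufficiently large. Let $\gamma$ be a closed geodesic of length $\ell\le\lambda's$. It has an embedded open tube whose radius $R$ tends to infinity as $s\to0$ or $s\to\infty$. For small $s$ we take the Margulis tube. For large $s$ we take $R=s/2-\ell/4$. This is possible because an arc between two distinct lifts of $\gamma$ closes up to an essential loop by means of an arc of $\gamma$ of length at most $\ell/2$.

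We glue a branched model into the tube and then correct the error. This scheme is familiar from the work of Gromov and Thurston~\cite{GT} and of Anderson~\cite{An} on metrics. Here we carry it out for connections.

\begin{defi}[Pair]
Let $V$ be an oriented Euclidean bundle of rank $3$. The cross product makes $V_\CC=V\otimes\CC$ a bundle of Lie algebras isomorphic to $\mathfrak{sl}(2,\CC)$. A {\em pair} is a connection $A=\nabla+i\phi$ on $V_\CC$, where $\nabla$ is a metric connection on $V$ and $\phi$ is a $V$-valued $1$-form acting by cross product. Its curvature is $\Theta_A=\Theta_\nabla-\frac12[\phi,\phi]+i\,d_\nabla\phi$. On $V_\CC$-valued forms we put $D_A=d_A+d_A^*$.
\end{defi}

An equivariant map $f$ to $\HH$ gives a flat pair, with $V=f^*T\HH$ and $\phi=df$. Then $V_\CC$ is the flat bundle of Killing fields of the target. Every flat pair arises in this way from its holonomy representation.

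Let $A_0$ be the pair of the identity map. Let $A_1$ be the pair of the smooth map
$$f_1(r,\vartheta,t)=(\varrho_1(r),2\vartheta,2t),$$
where $\varrho_1$ is a fixed increasing function, equal to $r^2$ near $0$ and to $r-\log2$ for $r\ge1$. The map $f_1$ is equivariant for $\gamma\mapsto\gamma^2$, so $A_1$ is defined on $\HH/\langle\gamma\rangle$. Off the axis we identify the two bundles by their cylindrical frames. For $r\ge1$, both pairs consist of the Levi-Civita connection and the coframe of a metric
\begin{equation}\label{e met}
dr^2+u^2d\vartheta^2+v^2dt^2,\qquad u=\tfrac12e^r-\psi,\quad v=\tfrac12e^r+\psi.
\end{equation}
Here $\psi=\frac12e^{-r}$ for $A_0$ and $\psi=2e^{-r}$ for $A_1$. We interpolate $\psi$ with a fixed cut-off function in the shell $R-1<r<R$. This gives a pair $A_\gamma$ on a bundle over $M$, equal to $A_1$ on the inner side of the shell and to $A_0$ on the outer side. With all derivatives, we have $|A_\gamma-A_0|=O(e^{-2r})$ for $r\ge1$ and $|\Theta_{A_\gamma}|=O(e^{-2R})$. The curvature is supported in the shell, so
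\begin{equation}\label{e curv}
\|\Theta_{A_\gamma}\|\le C\sqrt\ell\,e^{-R}.
\end{equation}
Unmarked norms in this section are $L^2$-norms for the hyperbolic metric of the domain.

\begin{lemma}\label{l model}
On $N=\HH$ or $N=\HH/\langle\gamma\rangle$, every compactly supported form satisfies $\|\alpha\|\le C\|D_{A_1}\alpha\|$.
\end{lemma}

\begin{proof}
Write $d_{A_0}=d_\nabla+T$. The formula of Matsushima and Murakami~\cite{MM} reads
$$D_{A_0}^2=d_\nabla d_\nabla^*+d_\nabla^*d_\nabla+(TT^*+T^*T).$$
The last operator equals $2$ in degrees $0$ and $3$. In degrees $1$ and $2$ it equals $4$, $3$ and $1$ on the scalar, skew and traceless symmetric parts. So, on any hyperbolic $3$-manifold,
\begin{equation}\label{e mm}
\|\alpha\|\le\|D_{A_0}\alpha\|.
\end{equation}

Put $D=D_{A_1}$. The maps $z\mapsto e^wz$ of the domain, coupled with $z\mapsto e^{2w}z$ on the target, act unitarily on forms and commute with $d_{A_1}$. So we may assume that $\alpha$ has pure degree and has a pure weight $m\in\mathbb Z$ for the rotations.

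{\em Even weights.} The map $f_2(r,\vartheta,t)=(r,2\vartheta,2t)$ is a double branched covering of $N$ onto $\HH$ or $\HH/\langle\gamma^2\rangle$. It is locally $2$-bi-Lipschitz off the axis, and it is at bounded distance from $f_1$. Pull-back and push-forward by the Lipschitz map $f_2$ commute with $d$. Hence they identify the $L^2$ de Rham complex of $A_0$ with the even part of that of $A_1$, with universal bounds. By Hodge decomposition, the desired inequality in all degrees says that every closed $L^2$-form has a primitive of controlled norm. So it follows from (\ref{e mm}).

{\em Odd weights.} The Killing fields $\partial_t$ and $\partial_\vartheta$ of the target differ by a factor $\pm i$. Put $W=\partial_t\pm i\partial_\vartheta$ on the domain. For one choice of sign, the terms coming from the target cancel in the corresponding combination of the two skew-adjoint generators of the action. This combination is then the Lie derivative $d_{A_1}\iota_W+\iota_Wd_{A_1}$. Its self-adjoint part acts on $\alpha$ as $\pm m$. Since $|m|\ge1$ and $|W|\le e^r$, we get
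\begin{equation}\label{e cartan}
\|\alpha\|^2\le2\int e^r|\alpha||D\alpha|.
\end{equation}

We remove the factor $e^r$ by a weighted estimate of Agmon type. By (\ref{e mm}) there is a universal $r_0$ such that $\|D\alpha'\|\ge0.9\|\alpha'\|$ for $\alpha'$ supported in $\{r\ge r_0\}$. Let $r_1>r_0+1$ and $\omega=\exp(\frac34\min\{r,r_1\})$. Take for $\alpha'$ the form $\omega\alpha$, cut off between $r_0$ and $r_0+1$. As $|d\omega|\le\frac34\omega$, we find
$$\|\omega\alpha\|\le C\|\omega D\alpha\|+C\|\alpha\|_{\{r\le r_0+1\}},$$
with $C$ independent of $r_1$. Next apply (\ref{e cartan}) to $\alpha$, cut off between $r_1$ and $r_1+1$. This gives
$$\|\alpha\|^2_{\{r\le r_0+1\}}\le Ce^{r_1}\|\alpha\|\|D\alpha\|+Ce^{-r_1/2}\|\omega\alpha\|^2.$$
For a large universal $r_1$ the last term is absorbed, and the lemma follows.
\end{proof}

Split a form on $M$ by a partition of unity with gradient $O(1/R)$, subordinate to $\{r<R-1\}$ and to the complement of $\{r\le R/2\}$. Apply Lemma~\ref{l model} to the first piece and (\ref{e mm}) to the second. Together with the Weitzenb\"ock formula, this yields
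\begin{equation}\label{e gap}
\|\alpha\|_{W^{1,2}}\le C\|D_{A_\gamma}\alpha\|.
\end{equation}
Since $M$ is complete, this holds whenever $\alpha$ and $D_{A_\gamma}\alpha$ are in $L^2$.

\begin{prop}\label{p ex}
Let $M$ be closed. There is a flat pair $A_\gamma+a$ with $\|a\|_{C^2}=o(1)$ as $s\to0$ or $s\to\infty$. Its holonomy $\rho_\gamma$ satisfies
$$\vol(\rho_\gamma)=\vol(M)-\frac{3\pi}2\ell+O(\ell e^{-2R}).$$
\end{prop}

\begin{proof}
Put $A=A_\gamma$ and $\sigma=\min\{1,s\}$. By the Margulis lemma, unit balls of $\HH$ project to $M$ with multiplicity at most $C/\sigma$. Integrating the local Sobolev inequality gives $\|\alpha\|_{L^4}^2\le C\sigma^{-1/2}\|\alpha\|_{W^{1,2}}^2$. Note that $\eta=\sqrt{\ell/\sigma}\,e^{-R}$ tends to zero in both cases.

We solve
$$D_A(a+b)=-\Theta_A-\tfrac12[a,a]$$
for a $1$-form $a$ and a $3$-form $b$. The self-adjoint elliptic operator $D_A$ is invertible by (\ref{e gap}). By (\ref{e curv}), the contraction principle gives a solution of $W^{1,2}$-norm at most $C\sqrt\ell\,e^{-R}$. On each unit ball of $\HH$ its $W^{1,2}$-norm is at most $C\eta$. By elliptic regularity it is smooth and $C^2$-small.

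The curvature $\Phi$ of $A+a$ equals $-d_A^*b=-D_Ab$. Bianchi's identity gives $d_A\Phi=-[a,\Phi]$. Moreover $|d_A^*\Phi|\le C|\Theta_A||b|$, and $\|b\|\le C\|\Phi\|$ by (\ref{e gap}). Using (\ref{e gap}) once more,
$$\|\Phi\|_{W^{1,2}}\le C(\eta+e^{-2R})\|\Phi\|_{W^{1,2}}.$$
Hence $\Phi=0$.

To compute the volume we use the imaginary part of the Chern--Simons functional,
$$\mathcal V(\nabla+i\phi)=\frac12\int_M\big(\langle\phi\wedge\Theta_\nabla\rangle-\det\phi\big).$$
On a flat pair it equals $\int_M\det\phi$, the volume of the holonomy. Its derivative at a pair $A'$ in the direction $a$ is $\frac12{\rm Im}\int_M\langle a\wedge\Theta_{A'}\rangle$, with the complex bilinear product. Therefore $\vol(\rho_\gamma)=\mathcal V(A)+O(\ell e^{-2R})$.

For the pair of a metric (\ref{e met}), the density of $\mathcal V$ with respect to $dr\,d\vartheta\,dt$ is
$$\tfrac12(u''v+uv''+u'v'-uv)=\tfrac14e^{2r}+O(e^{-2r}).$$
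So the shell contributes its hyperbolic volume, up to $O(\ell e^{-2R})$. The exterior contributes exactly its volume. The tube of radius $r=R-1$ contributes
$$4\pi\ell\sinh^2(r-\log2)=\pi\ell\sinh^2r-\frac{3\pi}2\ell+O(\ell e^{-2R}).\qedhere$$
\end{proof}

In the rest of the section $M$ may have cusps if $s$ is small.

\begin{prop}\label{p un}
There is $\e>0$ such that any two flat pairs $A',A''$ within $C^2$-distance $\e$ of $A_\gamma$ have conjugate holonomies.
\end{prop}

\begin{proof}
Put $A=A_\gamma$, and let $P=d_A^*d_A$ act on sections. H\"older norms are taken on unit balls of $\HH$. We first show that $P:C^{2,1/2}\to C^{0,1/2}$ has a uniformly bounded inverse.

We have $P=\nabla^*\nabla+Q$, where $Q$ has order zero and equals $2$ for $A_0$. So, outside a tube of universal radius $r_0$, Kato's inequality gives
\begin{equation}\label{e kato}
\Delta|u|\ge|u|-|Pu|,
\end{equation}
where $\Delta={\rm div}\,{\rm grad}$. By (\ref{e gap}), $P$ is invertible on $L^2$. If $u\in W^{1,2}$ and $Pu$ is bounded, then $u$ is bounded. Indeed, for a large constant $k$ the function $(|u|-k)_+$ is supported in the cusps, subharmonic and in $W^{1,2}$, hence zero. By Schauder's estimates it remains to prove $\|u\|_\infty\le C\|Pu\|_\infty$ for large $R$.

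Otherwise there is a sequence with $R_j\to\infty$, $\|u_j\|_\infty=1$ and $\|Pu_j\|_\infty\to0$. By (\ref{e kato}) and the maximum principle for bounded subsolutions, $|u_j|$ attains its supremum in $\{r\le r_0\}$. In the limit we get a bounded section $u\ne0$ on $\HH$ with $d_{A_1}^*d_{A_1}u=0$. The function $e^{-2r}$ is superharmonic, so the same principle gives $|u|\le Ce^{-2r}$. Let $\chi_n=\chi(t/n)$, with $\chi$ a cut-off function equal to $1$ near $0$. Then $\chi_nu\in L^2$ and
$$\|d_{A_1}(\chi_nu)\|^2=\int|d\chi_n|^2|u|^2=O(1/n).$$
This contradicts Lemma~\ref{l model}.

The inverse function theorem now gives a section $u$ of $C^{2,1/2}$-norm at most $C\e$ such that $a=\exp(u)\cdot A''-A'$ satisfies $d_A^*a=0$. Both connections are flat, so $d_Aa=-[A'-A,a]-\frac12[a,a]$. Hence $\|D_Aa\|\le C\e\|a\|$. The right side is finite because $M$ has finite volume. By (\ref{e gap}), $a=0$.
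\end{proof}

\begin{defi}[Branched sequence]
Let $\rho_j$ be non-elementary representations of $\pi_1(M_j)$, with boundary maps $\xi_j$. The sequence is {\em branched along} closed geodesics $\gamma_j$ if the following conditions hold for all sequences $x_j\in\HH$.
\begin{enumerate}
\item[(B1)] If $x_j$ lies on a lift of $\gamma_j$ and this lift is taken as the axis, then $\xi_j$, seen from $x_j$, converges to $z^2$.
\item[(B2)] If the distance from $x_j$ to the lifts of $\gamma_j$ tends to infinity, then $\delta_j(x_j)\to0$.
\end{enumerate}
\end{defi}

\begin{lemma}\label{l near}
Let $\rho_j$ be branched along $\gamma_j$, with $R_j\to\infty$. Then $\rho_j$ is the holonomy of a flat pair at $C^2$-distance $o(1)$ from $A_{\gamma_j}$.
\end{lemma}

\begin{proof}
Let $r_j\to\infty$ slowly. If $x\in\HH$ is within distance $r_j$ of a lift of $\gamma_j$, take that lift as the axis and put $(q_x,f_x)=(z^2,f_1)$. Otherwise put $(q_x,f_x)=(\id,\id)$. By (B1) and (B2) there are $g_x\in G$ such that $d_{f_x(x)}(g_x\xi_j,q_x)\to0$ in $L^2(\mu_x)$, uniformly in $x$.

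On $B(x,1)$, the map $f_x$ identifies the bundle of $A_{\gamma_j}$ with the trivial bundle of Killing fields. Composing with ${\rm Ad}(g_x^{-1})$ gives an isomorphism $I_x$ onto the flat bundle of $\rho_j$. We make these choices measurably and equivariantly. The pull-back of the flat connection by $I_x$ is $A_1$ or $A_0$, and in either case it is $o(1)$-close to $A_{\gamma_j}$.

On overlaps, $I_x^{-1}I_{x'}$ tends to the identity uniformly, with all derivatives. For two points of the same kind this follows from Remark~\ref{r norm}. For points of different kinds we also use (\ref{e osc}): at a point $x$ far from the axis, $z^2$ is close to the isometry that takes the cylindrical frame at $x$ to the one at $f_1(x)$.

Put $I(y)=\int\chi(d(x,y))I_x(y)\,dx$, where $\chi$ is a smooth kernel of mass $1$ supported in the unit ball. Replace $I$ by $I(I^TI)^{-1/2}$, the transpose being taken for the Killing forms. This is an equivariant isomorphism of Lie algebra bundles. On $B(x,1)$ it is $o(1)$-close to $I_x$ with all derivatives. The pull-back of the flat connection is the required pair.
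\end{proof}

\section{Rigidity of representations}\label{s rig}

We can now prove the two theorems stated in the introduction.

\begin{teo}\label{t main}
Let $1<\lambda<\lambda'<2$. There is $s_0$, depending only on $\lambda$ and $\lambda'$, such that the following holds if $s<1/s_0$, or if $M$ is closed and $s>s_0$.
\begin{enumerate}
\item To each closed geodesic $\gamma$ of length $\ell\le\lambda's$ there corresponds a boundary-unipotent representation $\rho_\gamma$ with $\vol(\rho_\gamma)=\vol(M)-\frac{3\pi}2\ell+E$. Uniformly in $M$ and $\gamma$, we have $E=o(s)$ as $s\to0$ and $E=O(\ell e^{\ell/2-s})$ as $s\to\infty$.
\item Every boundary-unipotent $\rho$ with $\df(\rho)\le\frac{3\pi}2\lambda s$ is conjugate to the holonomy or to one of the $\rho_\gamma$.
\end{enumerate}
\end{teo}

\begin{teo}\label{t all}
For each $\eta>0$ there is $\e>0$, independent of $M$, with the following property. If $\df(\rho)\le\min\{\e,(\frac{3\pi}2-\eta)s\}$, then $\rho$ is the holonomy of a hyperbolic metric on $M_0$ that is $(1+\eta)$-bi-Lipschitz to the given one. If moreover $\rho$ is boundary-unipotent, then it is conjugate to the holonomy of $M$.
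\end{teo}

\begin{rem}
Hyperbolic volumes are bounded below, and a closed $M$ contains an embedded ball of radius $s/2$. So the representations in this section have non-zero volume, and Proposition~\ref{p int} applies to them.
\end{rem}

The main step is the following proposition.

\begin{prop}\label{p str}
Suppose that $s_j\to0$, or that the $M_j$ are closed and $s_j\to\infty$. Let $\rho_j$ be boundary-unipotent and not conjugate to the holonomy, with $\df(\rho_j)\le\kappa s_j$ for a fixed $\kappa<3\pi$. Then a subsequence is branched along simple closed geodesics $\gamma_j$, whose lengths satisfy $(\frac{3\pi}2-o(1))\ell_j\le\df(\rho_j)$.
\end{prop}

We postpone its proof and first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{t main}]
For closed $M$, part (1) is Proposition~\ref{p ex}. For cusped $M$ and small $s$ we quote two results. The {\em normalized length} of a real homology class of a cusp torus is its length when the torus is scaled to area $1$.
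\begin{itemize}
\item If $\ell\le0.0996$, the normalized length $L$ of the meridian in the complete structure on $M\setminus\gamma$ satisfies $L^2-28.78<2\pi/\ell<L^2+16.17$ \cite[Corollary 6.13]{FPS}.
\item A class of normalized length $\hat L>7.5832$ is the surgery coefficient of a hyperbolic structure, the other cusps being kept complete. As $\hat L\to\infty$, uniformly in the manifold, the volume drops by $(\pi^2+o(1))/\hat L^2$. For a cone structure, the product of the cone angle and the core length is $(4\pi^2+o(1))/\hat L^2$ \cite[Theorem 1.2 and Section 5]{HK}.
\end{itemize}
The meridian gives back $M$. Half the meridian gives a cone structure of angle $4\pi$, whose holonomy kills the meridian. It therefore defines a boundary-unipotent representation $\rho_\gamma$ of $\pi_1(M)$. The developing map extends over $\gamma$ to a pseudo-developing map, so
$$\df(\rho_\gamma)=\frac{4\pi^2-\pi^2+o(1)}{L^2}=\Big(\frac{3\pi}2+o(1)\Big)\ell.$$
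This proves (1). The translation length of $\rho_\gamma(\gamma)$ is $(2+o(1))\ell$.

Consider a sequence of these cone holonomies with $s_j\to0$. By Proposition~\ref{p str}, a subsequence is branched along short geodesics $\gamma_j'$. If $\gamma_j'\ne\gamma_j$, then by (B2) the natural map is almost isometric along $\gamma_j$. So $\rho_{\gamma_j}(\gamma_j)$ would have translation length at most $(1+o(1))\ell_j$, which is false. Hence $\gamma_j'=\gamma_j$ for large $j$. By Lemma~\ref{l near}, $\rho_{\gamma_j}$ comes from a flat pair that is $o(1)$-close to $A_{\gamma_j}$, as in the closed case.

Suppose now that (2) fails along a sequence with $s_j\to0$ or $s_j\to\infty$. By Proposition~\ref{p str}, a subsequence of the $\rho_j$ is branched along geodesics $\gamma_j$ of length at most $(\lambda+o(1))s_j\le\lambda's_j$. By Lemma~\ref{l near} and Proposition~\ref{p un}, $\rho_j$ is conjugate to $\rho_{\gamma_j}$ along a further subsequence. This is a contradiction.
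\end{proof}

We begin the proof of Proposition~\ref{p str} with the case of small deficit. The next lemma makes no assumption on the cusps.

\begin{lemma}\label{l thin}
Suppose $\df(\rho_j)\to0$ and $\df(\rho_j)\le3\pi s_j$. Let $x_j\in(M_j)_0$ satisfy $\delta_j(x_j)\ge\e>0$. Then $x_j$ is at bounded distance from the core $\gamma_j$ of a Margulis tube, of length $\ell_j\to0$. Along a subsequence, {\rm(B1)} holds with $z^k$ in place of $z^2$ for some $k\ge2$, and the integral of $\delta_j$ over the tube is at least $(\tau(k)-o(1))\ell_j$.
\end{lemma}

\begin{proof}
By (\ref{e har}), the unit ball of $M_j$ at $x_j$ has volume at most $C\df(\rho_j)/\e$, which tends to zero. So $x_j$ lies deep inside a Margulis tube, at some distance $r_j$ from its core. At most $1+C/(\ell_je^{r_j})$ powers of $\gamma_j$ move a lift of $x_j$ by less than $2$. Hence the unit ball has volume at least $c\min\{1,\ell_je^{r_j}\}$, and
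$$\ell_je^{r_j}\le C\df(\rho_j)/\e\le C\ell_j/\e.$$
Thus $r_j$ is bounded and $\ell_j\to0$. In particular the radius of the tube tends to infinity.

Lift $\gamma_j$ to the axis, with $o$ the point nearest to a lift of $x_j$. For fixed $T\ge1$ and large $j$ we have
$$\int_{B(o,T)}\delta_j\le(2T/\ell_j+1)\df(\rho_j)\le20T.$$
By Theorem~\ref{t rat}, a subsequence converges after normalization to a rational map $f$. Its degree $k$ is at least $2$, because $\delta_f$ does not vanish identically.

Along a subsequence, suitable powers of $\gamma_j$ converge to a loxodromic element $h$ with the same axis. By equivariance and Remark~\ref{r norm}, $fh=gf$ for some $g\in G$. So the finite critical set of $f$ is $h$-invariant, and it lies in $\{0,\infty\}$. Hence $f=z^k$ up to $G$. Every point of $\gamma_j$ is within $\ell_j$ of the image of $o$, which gives the analogue of (B1). The last claim follows from Lemma~\ref{l tau}, by integrating over tubes of fixed radius.
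\end{proof}

\begin{proof}[Proof of Theorem~\ref{t all}]
Take a sequence with $\df(\rho_j)\to0$ and $\df(\rho_j)\le(\frac{3\pi}2-\eta)s_j$. Since $\tau(k)\ge\frac{3\pi}2$ and $\ell_j\ge s_j$, Lemma~\ref{l thin} forces $\delta_j\to0$ uniformly on $(M_j)_0$. By (\ref{e close}), the pull-back of the hyperbolic metric by $F_j$ is the required metric for large $j$. The last claim follows from Proposition~\ref{p cusp}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p str} when $s_j\to0$]
By Proposition~\ref{p cusp} there are points of $(M_j)_0$ where $\delta_j$ is bounded below. Lemma~\ref{l thin} gives $\gamma_j$ and $k$. Since $\tau(3)=4\pi>\kappa$, we have $k=2$. This gives (B1) and the bound on $\ell_j$. If (B2) failed for points of $(M_j)_0$, the same lemma would give a second, disjoint tube. This is impossible because $2\tau(2)=3\pi>\kappa$. In particular $\delta_j\to0$ uniformly on $\partial(M_j)_0$, so (B2) holds in the cusps by Proposition~\ref{p cusp}.
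\end{proof}

When the systole is large the deficit is no longer small, and it could be concentrated near a given point. We rule this out by counting the critical points that lie beyond a large sphere.

\begin{lemma}\label{l two}
Let $M_j$ be closed, with $s_j\to\infty$ and $\df(\rho_j)\le\kappa s_j$ for a fixed $\kappa<3\pi$. Seen from any points $x_j$, a subsequence of $\xi_j$ converges to a rational map of degree $1$ or $2$.
\end{lemma}

\begin{proof}
Put $x_j=o$. The ball $B(o,s_j/2)$ embeds in $M_j$. So the radial distribution $m_j$ of $\delta_j\,d\vol$ on this ball has mass at most $\kappa s_j$. Fix $\kappa'$ with $2\kappa<\kappa'<6\pi$. By the rising sun lemma, the set of radii $T$ such that $m_j[T,T+u]>\kappa'u$ for some $u>0$ has measure at most $\kappa s_j/\kappa'$. Its complement is thus a definite proportion of $[0,s_j/2]$. Using also the two-sided maximal inequality, we find $K$ and radii $T_j$, with $T_j\to\infty$ and $s_j/2-T_j\to\infty$, such that
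\begin{equation}\label{e sun}
m_j[T_j,T_j+u]\le\kappa'u,\qquad m_j[T_j-u,T_j+u]\le Ku\qquad(u>0).
\end{equation}
Let $B_j=\overline B(o,T_j)$.

Take points $y_j\in\partial B_j$ with $\delta_j(y_j)$ bounded below. Use coordinates in which $y_j=(0,1)$ and the centre of $B_j$ is $(0,e^{T_j})$. Then $B_j$ converges to the horoball $\mathcal O$. By (\ref{e sun}) and Theorem~\ref{t rat}, a subsequence of $\xi_j$ converges after normalization to a rational map $f$ of degree at least $2$. Such a map has a critical point in $\CC$.

Consider several such sequences $y_j^1,\dots,y_j^n$, with mutual distances tending to infinity and with limits $f^1,\dots,f^n$. Let $b$ be the total number of critical points of the $f^i$ in $\CC$, counted with multiplicity. Corollary~\ref{c tau} and (\ref{e sun}) give $\frac{3\pi}2b\le\kappa'$. Hence $n\le b\le3$. Passing to a subsequence, we take a maximal such family, which may be empty. Then $\delta_j\to0$ at all points of $\partial B_j$ that diverge from the $y_j^i$.

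We now patch the smoothing $\xi_j^{B_j}$ with the maps $f^i$. Work in the coordinates and the normalization at $y_j^i$, and put $f=f^i$. As $z_0\to\infty$, the maps $w\mapsto f(z_0+w)$ converge to the identity after normalization, locally uniformly on $\CC$. So $f^{\mathcal O}=f\circ(\id+e)$ near infinity, where $e$ and its derivative tend to zero. On each fixed annulus $a\le|z|\le a+1$ with $a$ large, $\xi_j^{B_j}\to f^{\mathcal O}$ in $C^1$. Thus, if $a_j\to\infty$ slowly, then
$$\xi_j^{B_j}=f\circ(\id+e_j)\quad\text{on }a_j\le|z|\le a_j+1,\qquad\|e_j\|_{C^1}\to0.$$
We cut off $e_j$ in this annulus and use $f$ on $\{|z|\le a_j\}$.

Doing this for each $i$ gives a quasiregular map $\psi_j:S\to S$. By Lemma~\ref{l loc}, its dilatation tends to $1$ and its total branching is $b$. Since $b\le3$, the Riemann--Hurwitz formula gives $\deg\psi_j\le2$. In the original coordinates, $\psi_j$ equals $\xi_j^{B_j}$ outside $n$ discs whose diameters tend to zero.

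Write $\psi_j=h_j\circ\varphi_j$, with $h_j$ rational and $\varphi_j$ quasiconformal homeomorphisms that tend uniformly to the identity. Up to $G$, the map $h_j$ is given by a $2$-plane of polynomials of degree at most $2$. These planes have a convergent subsequence. So, after normalization, $\psi_j$ converges to a rational map of degree $1$ or $2$, locally uniformly off a finite set. By Lemma~\ref{l app}, $\xi_j$ has the same limit in measure.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p str} when $s_j\to\infty$]
Up to $G$, a rational map of degree $2$ is determined by the geodesic $l$ that joins its critical points. Call it $q_l$. By Lemmas~\ref{l bcg} and~\ref{l tau}, its density is a positive function of the distance from $l$ that tends to zero at infinity. Let $2\e$ be its value on $l$. Put $Z_j=\{x\in\HH:\delta_j(x)\ge\e\}$, and let $\mathcal L_j$ be the set of complete geodesics contained in $Z_j$.

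By Lemma~\ref{l two}, every limit seen from points of $Z_j$ is a map $q_l$, with $l$ at bounded distance from the base point. So to each $x\in Z_j$ we can attach a geodesic $l_x$, at bounded distance from $x$, such that $\xi_j$ seen from $x$ is $o(1)$-close to $q_{l_x}$, uniformly in $x$. For each fixed $T$, the following statements hold in $B(x,T)$, uniformly in $x\in Z_j$.
\begin{enumerate}
\item[(a)] If $x'\in Z_j$, then $l_{x'}$ is $o(1)$-close to $l_x$. This follows from Remark~\ref{r norm}.
\item[(b)] Points that are $o(1)$-close to $l_x$ belong to $Z_j$.
\item[(c)] A member of $\mathcal L_j$ is $o(1)$-close to $l_x$. Indeed, in the limit it is a geodesic that stays at bounded distance from $l$.
\end{enumerate}

Start at a point of $l_x$ near $x$, and move by unit steps in both directions, each time along the geodesic attached to the current point. By (a) and (b), this gives a bi-infinite broken geodesic with sides $1+o(1)$ and angles $\pi-o(1)$. Such a path is uniformly $o(1)$-close to a complete geodesic, which belongs to $\mathcal L_j$ by (b). So $Z_j$ lies within bounded distance of the union of $\mathcal L_j$.

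Suppose that two members of $\mathcal L_j$ come within a fixed distance of each other. Applying (c) repeatedly, we see that for large $j$ they stay close forever, so they coincide. Hence the distances between distinct members tend to infinity uniformly. The set $\mathcal L_j$ is invariant and $M_j$ is compact. Therefore $\mathcal L_j$ projects to finitely many simple closed geodesics, with disjoint embedded tubes whose radii tend to infinity.

Property (B1) holds along these geodesics by (c). If $\delta_j(x_j)$ is bounded below, then every limit seen from $x_j$ has degree $2$. So $x_j$ stays at bounded distance from $Z_j$. This gives (B2). It also shows that $\mathcal L_j$ is non-empty, because such points $x_j$ exist by Proposition~\ref{p cusp}.

Let $\ell_j$ be the total length of the closed geodesics. By (B1) and Lemma~\ref{l tau},
$$\Big(\frac{3\pi}2-o(1)\Big)\ell_j\le\df(\rho_j)\le\kappa s_j.$$
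Thus $\ell_j<2s_j$ for large $j$, and there is exactly one closed geodesic.
\end{proof}

\section{Corollaries}\label{s cor}

\begin{cor}\label{c gap}
As $s\to0$ we have $\gap(M)=(\frac{3\pi}2+o(1))s$. For closed $M$ we have $\gap(M)=\frac{3\pi}2s+O(se^{-s/2})$ as $s\to\infty$, and $\gap(M)\ge cs$ for all $s$, with a universal $c>0$.
\end{cor}

\begin{proof}
Fix $\lambda$ and $\lambda'$. By Theorem~\ref{t main}, at both ends $\gap(M)$ is the least deficit of the $\rho_\gamma$. For large $s$, the function $\frac{3\pi}2\ell-C\ell e^{\ell/2-s}$ is increasing on $[s,\lambda's]$. This gives the two formulas. For bounded $s$, the last claim follows from Theorem~\ref{t all}.
\end{proof}

The degree inequality of Gromov and Thurston gains a term that grows with the systole.

\begin{cor}
Let $f:M\to N$ be a map of closed oriented hyperbolic $3$-manifolds that is not homotopic to a locally isometric covering, and let $s$ be the systole of $M$. Then $\vol(M)-|\deg f|\vol(N)$ is at least $cs$, and it is at least $\frac{3\pi}2s-O(se^{-s/2})$ as $s\to\infty$.
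\end{cor}

\begin{proof}
The representation $f_*$ has volume $\deg(f)\vol(N)$. An isometry conjugating the holonomy of $M$ to $f_*$ would descend to a covering homotopic to $f$. Hence $\df(f_*)\ge\gap(M)$.
\end{proof}

On the other hand, no sequence of closed manifolds of growing systole has a gap proportional to the volume.

\begin{cor}
Let $M_j$ be closed with $s_j\to\infty$, for instance a tower of finite regular covers whose groups have trivial intersection. Then $\gap(M_j)\to\infty$, while $\gap(M_j)\le\frac{3\pi}2\log\vol(M_j)+O(1)$.
\end{cor}

\begin{proof}
An embedded ball of radius $s_j/2$ gives $s_j\le\log\vol(M_j)+O(1)$. Now apply Corollary~\ref{c gap}.
\end{proof}

\begin{rem}
Some restriction on $s$ is needed for the constant $3\pi/2$. The Weeks manifold has volume less than $1$ and systole greater than $1/2$, so its trivial representation has deficit less than $2s$. The bound $2$ on $\lambda$ in Theorem~\ref{t main} cannot be raised either. If $s$ is small and $M$ has two shortest geodesics, then by \cite{HK} both can be given cone angle $4\pi$, and the deficit is $(3\pi+o(1))s$.
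\end{rem}

\end{document}
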